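\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bB}{\mathbb B}
\newcommand{\bC}{\mathbb C}
\newcommand{\bD}{\mathbb D}
\newcommand{\bE}{\mathbb E}
\newcommand{\bT}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\ol}{\overline}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Mult}{Mult}
\DeclareMathOperator{\Lip}{Lip}

\title{Totally null sets and radial limits of bounded holomorphic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Rudin conjectured that a bounded holomorphic function on the unit ball of
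$\bC^d$ has radial limits outside of a totally null set, that is, almost
everywhere with respect to each representing measure. We show that this is
false for every $d\ge2$: radial limits can fail to exist at every point of the
boundary of an analytic disc. We then prove that the conjecture becomes true if
radial limits are replaced with limits of logarithmic means, and that the compact
exceptional sets in this Fatou theorem are exactly the totally null ones.
Our counterexample is a multiplier of every Hardy--Sobolev space that is larger
than the Drury--Arveson space. Together with results of Ahern and Cohn and of
Chalmoukis and Hartz, this determines the Hardy--Sobolev spaces whose multipliers
have radial limits outside of totally null sets.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $\bD$ be the open unit disc and let $\bT=\partial\bD$. Two classical theorems
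single out the subsets of $\bT$ of Lebesgue measure zero. By Fatou's theorem, a
bounded holomorphic function on $\bD$ has radial limits outside of such a set.
By the Rudin--Carleson theorem and its converse, the compact ones are precisely the
peak interpolation sets of the disc algebra.

On the unit ball $\bB_d$ of $\bC^d$, the second theorem has a well known
counterpart. Let $A(\bB_d)$ be the ball algebra. A probability measure $\mu$ on
$\partial\bB_d$ is a \emph{representing measure} if
\[
  \int_{\partial\bB_d} g\,d\mu=g(0)\quad\text{for all } g\in A(\bB_d).
\]
A Borel set is \emph{totally null} if every representing measure gives it mass
zero. The compact totally null sets are the peak sets, and also the peak
interpolation sets, of $A(\bB_d)$; see \cite[Theorem 10.1.2]{Rudin08}. For
$d\ge2$, being totally null is much more restrictive than being null for the
normalized surface measure $\sigma$. For example, by an \emph{analytic disc} we
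will mean a continuous map $\varphi:\ol\bD\to\ol{\bB_d}$, holomorphic in $\bD$,
with $\varphi(0)=0$ and $\varphi(\bT)\subset\partial\bB_d$. The image
$\mu_\varphi$ of normalized arc length under $\varphi$ is a representing measure,
so the curve $\varphi(\bT)$ is never totally null.

It is natural to ask if Fatou's theorem extends in the same way. Let
$f\in H^\infty(\bB_d)$ and write $f_r(\zeta)=f(r\zeta)$. For each representing
measure $\mu$, the functions $f_r$ converge in the weak-$*$ topology of
$L^\infty(\mu)$ as $r\nearrow1$. Rudin conjectured that they also converge
$\mu$-almost everywhere; see \cite[Section 11.3]{Rudin08}. Equivalently:
\begin{quote}
\emph{Every $f\in H^\infty(\bB_d)$ has radial limits outside of a totally null set.}
\end{quote}
For rotation invariant $\mu$, the conclusion follows by applying Fatou's theorem on
slices. Nagel and Rudin \cite{NR78} proved it for arc length on $C^1$ curves that
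are nowhere complex tangential. To the best of our knowledge, the general case has
remained open.

Further evidence comes from the Hardy--Sobolev spaces $\cH_s$, $s\in\mathbb R$.
These consist of the holomorphic functions on $\bB_d$ whose homogeneous expansion
$f=\sum_n p_n$ satisfies
\[
  \sum_{n=0}^\infty (n+1)^{2s}\|p_n\|^2_{L^2(\sigma)}<\infty .
\]
Following \cite{CD16,BHM18}, a measure $\mu$ on $\partial\bB_d$ is
\emph{$\Mult(\cH_s)$-Henkin} if $\int q_n\,d\mu\to0$ for each sequence of
polynomials $q_n$ that is bounded in the multiplier algebra $\Mult(\cH_s)$ and
tends to zero pointwise on $\bB_d$. A Borel set is
\emph{$\Mult(\cH_s)$-totally null} if it is $|\mu|$-null for all such $\mu$. We have
$\Mult(\cH_0)=H^\infty(\bB_d)$, and for $s=0$ the theorems of Henkin and of Cole
and Range show that one recovers the classical notion \cite[Chapter 9]{Rudin08}.

For $\frac{d-1}2<s\le\frac d2$, Ahern and Cohn \cite{AC89} showed that functions
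in $\cH_s$ have boundary limits outside of a set of capacity zero. Chalmoukis and
Hartz \cite{CH22} proved that in this range, a compact set has capacity zero if and
only if it is $\Mult(\cH_s)$-totally null. In \cite{CH24}, they obtained both
results for the Drury--Arveson space, which is the end point $s=\frac{d-1}2$.
Thus, the analogue of Rudin's conjecture holds in all of these spaces. The proofs
depend on the positivity of the real part of the reproducing kernel, which is lost
for $s<\frac{d-1}2$.

\subsection{Main results}
Our first result shows that Rudin's conjecture is false. It already fails for
measures of the form $\mu_\varphi$, and it cannot be saved by passing to a fixed
sequence of radii.

\begin{thm}\label{thm:counter}
Let $d\ge2$, let $(r_j)$ be a sequence in $(0,1)$ that increases to $1$, and let
$\omega:(0,2]\to(0,\infty)$ be increasing with
$\lim_{t\searrow0}\omega(t)/\sqrt t=\infty$. Then there exist an analytic disc
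$\varphi$ and a function $f\in H^\infty(\bB_d)$ such that
\begin{enumerate}[label=\normalfont{(\alph*)}]
\item $\varphi$ is injective on $\bT$ and has modulus of continuity $O(\omega)$,
\item the sequence $(f(r_j\zeta))_j$ diverges for every $\zeta\in\varphi(\bT)$, and
\item $f\in\Mult(\cH_s)$ for every $s<\frac{d-1}2$.
\end{enumerate}
\end{thm}

The condition on $\omega$ cannot be relaxed, as the following consequence of
classical results shows.

\begin{prop}\label{prop:holder}
Let $\varphi$ be an analytic disc that is H\"older continuous of order $\frac12$.
Then every $f\in H^\infty(\bB_d)$ has radial limits $\mu_\varphi$-almost everywhere.
\end{prop}

Theorem \ref{thm:counter} might suggest that totally null sets have little to do
with the pointwise boundary behavior of bounded functions. Our second result shows
that they are the correct exceptional sets, once one averages along the radius
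with respect to hyperbolic length. Define the \emph{logarithmic means} of $f$ by
\[
  L_tf(\zeta)=\frac1{\log\frac1{1-t}}\int_0^t f(r\zeta)\,\frac{dr}{1-r}
  \qquad(\zeta\in\partial\bB_d,\ 0<t<1).
\]
If $f$ has a radial limit at $\zeta$, then $L_tf(\zeta)$ tends to this limit as
$t\nearrow1$.

\begin{thm}\label{thm:fatou}
Let $d\ge1$.
\begin{enumerate}[label=\normalfont{(\alph*)}]
\item For every $f\in H^\infty(\bB_d)$, the limit
$f^*(\zeta)=\lim_{t\nearrow1}L_tf(\zeta)$ exists for all $\zeta$ outside of a
totally null Borel set. Moreover, $f_r\to f^*$ in the weak-$*$ topology of
$L^\infty(\mu)$ for every representing measure $\mu$.
\item A compact set $E\subset\partial\bB_d$ is totally null if and only if there
exists $f\in H^\infty(\bB_d)$ such that $\lim_{t\nearrow1}L_tf(\zeta)$ exists for
no $\zeta\in E$.
\end{enumerate}
\end{thm}

Part (b) may be compared with \cite[Theorem 1.2]{CH22}, which describes the compact
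totally null sets of a regular unitarily invariant complete Pick space as the sets
on which some function in the space has infinite radial limits.

Theorem \ref{thm:counter} and Proposition \ref{prop:holder} are proved in Section
\ref{sec:counter}, and Theorem \ref{thm:fatou} is proved in Section
\ref{sec:fatou}. The two sections are independent of each other.

\subsection{Applications}
Theorem \ref{thm:counter} shows that the Drury--Arveson space marks the exact end of
the range in which the multiplier form of Rudin's conjecture is valid.

\begin{cor}\label{cor:threshold}
Let $d\ge2$ and $s\in\mathbb R$. Every multiplier of $\cH_s$ has radial limits
outside of a $\Mult(\cH_s)$-totally null set if and only if $s\ge\frac{d-1}2$.
\end{cor}

\begin{proof}
Every representing measure is $\Mult(\cH_s)$-Henkin, so Theorem
\ref{thm:counter} gives necessity. Conversely, let $f\in\Mult(\cH_s)\subset\cH_s$
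and let $E$ be the Borel set on which $f$ has no radial limit. If $s>\frac d2$, then
$f$ is continuous up to the boundary and $E$ is empty. If
$\frac{d-1}2<s\le\frac d2$, then every compact subset of $E$ has capacity zero by
\cite{AC89}, and hence is $\Mult(\cH_s)$-totally null by \cite[Theorem 1.1]{CH22}.
By regularity of measures, so is $E$. For $s=\frac{d-1}2$, apply
\cite[Theorems 1.1 and 1.3]{CH24}.
\end{proof}

The weak-$*$ limits of $(f_r)$ are a priori defined separately for each
representing measure, and there are uncountably many mutually singular such
measures if $d\ge2$. Theorem \ref{thm:fatou} realizes all of these limits by one
explicit Borel function, and this realization respects products.

\begin{cor}\label{cor:hom}
The map $f\mapsto f^*$ is a homomorphism from $H^\infty(\bB_d)$ into the algebra of
bounded Borel functions on $\partial\bB_d$ modulo totally null sets.
\end{cor}

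\begin{proof}
Linearity is clear. Let $f,g\in H^\infty(\bB_d)$ and let $\mu$ be a representing
measure. For $r<1$, the function $g_r$ belongs to $A(\bB_d)$, so
$(fg_r)^*=f^*g_r$ in $L^\infty(\mu)$. As $r\nearrow1$, the right-hand side tends
weak-$*$ to $f^*g^*$. By Equation \eqref{eqn:weak_star} below and dominated
convergence, the left-hand side tends weak-$*$ to $(fg)^*$.
\end{proof}

\section{Preliminaries}

We write $A\lesssim B$ if $A\le CB$ for a constant $C$, and $A\approx B$ if also
$B\lesssim A$.

\subsection{The Kor\'anyi metric}
The function $d_K(z,w)=|1-\ip zw|^{1/2}$ satisfies the triangle inequality on
$\ol{\bB_d}$ and is a metric on $\partial\bB_d$. For $z\in\partial\bB_d$, we have
\begin{equation}\label{eqn:volume}
  \sigma(\{\zeta:|1-\ip z\zeta|<x\})\approx x^d\qquad(0<x\le2);
\end{equation}
see \cite[Section 5.1]{Rudin08}. If $h$ is a function on $\partial\bB_d$, then
$\Lip(h)$ denotes its Lipschitz constant with respect to $d_K$. The functions with
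$\Lip(h)<\infty$ are dense in $C(\partial\bB_d)$.

\begin{lem}\label{lem:lip}
If $f\in H^\infty(\bB_d)$ and $\|f\|_\infty\le1$, then
$\Lip(f_r)\le3(1-r)^{-1/2}$ for $0\le r<1$.
\end{lem}

\begin{proof}
Let $\zeta,\xi\in\partial\bB_d$ and $x=d_K(\zeta,\xi)^2/(1-r^2)$. The Schwarz--Pick
lemma \cite[Theorem 8.1.4]{Rudin08} yields
\[
  \tfrac14|f(r\zeta)-f(r\xi)|^2\le1-\frac{(1-r^2)^2}{|1-r^2\ip\zeta\xi|^2}
  \le1-\frac1{(1+x)^2}\le2x. \qedhere
\]
\end{proof}

\subsection{Multipliers}
For $a>0$, let $\cD_a(\bB_d)$ be the Hilbert space with reproducing kernel
$K_a(z,w)=(1-\ip zw)^{-a}$. If $a=d-2s$, then $\cD_a(\bB_d)=\cH_s$ with equivalent
norms. Hence the range $s<\frac{d-1}2$ corresponds to $a>1$.

It will suffice to work with $d=2$ and $1<a<2$. In this case, we abbreviate
$\cD_a=\cD_a(\bB_2)$. Let $d\nu_a=(1-|z|^2)^{a-1}dV$, where $V$ is Lebesgue measure
on $\bB_2$, and let $R=z_1\partial_1+z_2\partial_2$. Comparing homogeneous
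expansions gives
\begin{equation}\label{eqn:norm}
  \|u\|^2_{\cD_a}\approx\int_{\bB_2}(|u|^2+|Ru|^2)\,d\nu_a,
\end{equation}
and shows that the inclusion $\cD_a\subset L^2(\nu_a)$ is compact. For holomorphic
$g$, we put $T_gu=u\,Rg$ and let $\|T_g\|_a\in[0,\infty]$ be the norm of
$T_g:\cD_a\to L^2(\nu_a)$. This operator is compact if $g$ is a polynomial. The
following facts are standard.

\begin{lem}\label{lem:mult}
Let $1<a<2$.
\begin{enumerate}[label=\normalfont{(\alph*)}]
\item If $g\in H^\infty(\bB_2)$ and $\|T_g\|_a<\infty$, then $z\mapsto g(z_1,z_2)$
is a multiplier of $\cD_b(\bB_d)$ for all $d\ge2$ and all $b\ge a$.
\item If $g$ is a polynomial, then
$\|T_g\|_a^2\le\sup_{z}\int|K_a(z,w)|\,|Rg(w)|^2\,d\nu_a(w)$.
\item We have $\sup_z\int|K_a(z,w)|\,d\nu_a(w)<\infty$, and for $z,q\in\bB_2$,
\[
  \int_{\bB_2}\frac{|K_a(z,w)|}{|1-\ip wq|^4}\,d\nu_a(w)
  \lesssim(1-|q|)^{a-2}\,|K_a(z,q)|,
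\]
where the implied constant only depends on $a$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Since $R(gu)=gRu+T_gu$, it follows from \eqref{eqn:norm} that
$g\in\Mult(\cD_a)$. Hence $(C^2-g(z)\ol{g(w)})K_a(z,w)$ is a positive kernel on
$\bB_2$ for some $C$. By the Schur product theorem, the same holds for $K_b$ with
$b\ge a$. Finally, for $z=(z',z'')\in\bC^2\times\bC^{d-2}$, we have
$K_b(z,w)=\sum_n\binom{b+n-1}n\ip{z''}{w''}^nK_{b+n}(z',w')$.

(b) Let $dm=|Rg|^2d\nu_a$ and let $\iota:\cD_a\to L^2(m)$ be the inclusion. Then
$\iota\iota^*$ is the integral operator with kernel $K_a$, and the Schur test
applies.

(c) By \eqref{eqn:volume}, the set $\{w:|1-\ip zw|<x\}$ has $\nu_a$-measure
$\lesssim x^{a+2}$. Summing over dyadic values of $x$, we obtain
\[
  \int_{\{|1-\ip zw|<x\}}|K_a(z,w)|\,d\nu_a(w)\lesssim x^2,\qquad
  \int_{\bB_2}\frac{d\nu_a(w)}{|1-\ip wq|^4}\lesssim(1-|q|)^{a-2}.
\]
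Now let $x=|1-\ip zq|\ge1-|q|$. The second estimate takes care of the region
$|1-\ip zw|\ge x/4$. On its complement, the triangle inequality gives
$|1-\ip wq|\ge x/4$. By the first estimate, the contribution of the complement is
therefore $\lesssim x^{-2}\le(1-|q|)^{a-2}x^{-a}$.
\end{proof}

\section{Proof of Theorem \ref{thm:counter}}\label{sec:counter}

The construction takes place in $\bB_2$, and it is guided by the following model.
For large $N$, the disc $\{z_2=N^{-1/2}z_1^N\}$ is uniformly close to the slice
$\{z_2=0\}$. The polynomial
\[
  z_1^N\big(\sqrt N\,z_2-z_1^N\big)
\]
vanishes on this disc, is bounded on $\bB_2$ independently of $N$, and is small
away from the boundary of the slice. However, its modulus becomes comparable to $1$
if one moves a distance $1/N$ from the boundary of the disc along a radius of the
ball. We will carry this over from the slice to a class of discs that is stable
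under the perturbation, with constants that do not depend on the disc, and then
iterate.

\subsection{Perturbing a disc}
For $\zeta\in\bC^2$, let $J\zeta=(-\ol{\zeta_2},\ol{\zeta_1})$. If $|\zeta|=1$,
then $\zeta,J\zeta$ is an orthonormal basis, and $\ip z{J\zeta}=\det(\zeta,z)$.

\begin{defn}
Let $\varphi=(\varphi_1,\varphi_2)$ be an analytic disc in $\ol{\bB_2}$ whose
components are polynomials. Put $\gamma(\theta)=\varphi(e^{i\theta})$ and
$v(\theta)=-i\ip{\gamma'(\theta)}{\gamma(\theta)}$. The function $v$ is real since
$|\gamma|=1$. Given $c>0$, we say that $\varphi$ is \emph{$c$-regular} if $\varphi$
is injective on $\bT$ and $\frac32c<v<3c$.
\end{defn}

Fix a $c$-regular disc $\varphi$ of degree $D$, and let $\Gamma=\varphi(\bT)$. For
a polynomial $p$, write $p^\#(\lambda)=\ol{p(1/\ol\lambda)}$. For small $\delta>0$,
we define
\[
  N=\lfloor c/\delta^2\rfloor,\qquad
  \varphi_\delta(\lambda)=\sqrt{1-\delta^2}\,\varphi(\lambda)
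  +\delta\lambda^N\big(-\varphi_2^\#(\lambda),\varphi_1^\#(\lambda)\big).
\]
If $N>D$, then $\varphi_\delta$ is a polynomial map of degree at most $N$ that
vanishes at $0$. Its boundary curve is
\[
  \gamma_\delta(\theta)=\sqrt{1-\delta^2}\,\gamma(\theta)
  +\delta e^{iN\theta}J\gamma(\theta),
\]
which lies in the sphere. Thus, $\varphi_\delta$ is again an analytic disc. This
recursion is a variant of the one that defines the Rudin--Shapiro polynomials
\cite{Rudin59}. Rapidly oscillating perturbations in complex tangential directions
are also familiar from constructions of proper holomorphic maps, such as
\cite{Low85}.

In this subsection, the constants in $\lesssim$ do not depend on $\varphi$, $c$ or
$\delta$. In contrast, the symbols $O(\cdot)$ and $o(\cdot)$ refer to $\delta\to0$
with all other data fixed. They are uniform in $\theta$ and in the point of the ball.

\begin{lem}\label{lem:disc}
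For all sufficiently small $\delta$, the disc $\varphi_\delta$ is
$\frac32c$-regular. Moreover, $\Delta=\varphi_\delta-\varphi$ satisfies
$|\Delta|\le2\delta$ and
$|\Delta(\lambda)-\Delta(\lambda')|\le3(c\,|\lambda-\lambda'|)^{1/2}$ on $\ol\bD$.
\end{lem}

\begin{proof}
Differentiating $\gamma_\delta$, we find that
\[
  -i\ip{\gamma_\delta'}{\gamma_\delta}=v+N\delta^2+O(\delta)=v+c+o(1).
\]
For small $\delta$, this lies strictly between $\frac94c$ and $\frac92c$.

To prove injectivity, observe that $\ip{\gamma(\theta+x)}{J\gamma(\theta)}$ and
$\ip{J\gamma(\theta+x)}{\gamma(\theta)}$ are $O(|x|)$. Hence
\[
  \operatorname{Im}\ip{\gamma_\delta(\theta+x)}{\gamma_\delta(\theta)}
  =v(\theta)x+\delta^2\sin(Nx)+O(\delta|x|+x^2).
\]
We have $|\delta^2\sin(Nx)|\le c|x|$ and $v>\frac32c$. So there is $x_0>0$ such that
$\gamma_\delta(\theta+x)\ne\gamma_\delta(\theta)$ for $0<|x|\le x_0$ and all small
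$\delta$. For $x_0\le|x|\le\pi$, the same conclusion holds because $\varphi$ is
injective on $\bT$ and $\gamma_\delta\to\gamma$ uniformly.

The bound $|\Delta|\le2\delta$ holds on $\bT$, hence on $\ol\bD$. Bernstein's
inequality gives $|\Delta'|\le2\delta N$. Finally,
$\min(4\delta,2\delta Nt)\le(8\delta^2Nt)^{1/2}\le3(ct)^{1/2}$ for $t>0$.
\end{proof}

The next lemma is the main step. The essential point is that its constants do not
depend on the disc.

\begin{lem}\label{lem:main}
There exist constants $C_0$ and $C_a$, $1<a<2$, with the following property. If
$\varphi$ is $c$-regular and $0<\eta<\frac1{200}$, then there are polynomials
$g_\delta$ on $\bC^2$, defined for small $\delta>0$, such that
\begin{enumerate}[label=\normalfont{(\alph*)}]
\item $|g_\delta|\le C_0$ on $\ol{\bB_2}$, and $g_\delta\to0$ uniformly on compact
subsets of $\ol{\bB_2}\setminus\Gamma$ as $\delta\to0$,
\item $|g_\delta(\zeta)|<\eta$ and $|g_\delta((1-\delta^2)\zeta)|>\frac1{10}$ for
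all $\zeta\in\varphi_\delta(\bT)$, and
\item $\limsup_{\delta\to0}\|T_{F+g_\delta}\|_a\le\max(\|T_F\|_a,C_a)$ for every
polynomial $F$ and all $1<a<2$.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: Definition of $g_\delta$.} Let
\[
  \Psi(z,\lambda)=1-z_1\varphi_1^\#(\lambda)-z_2\varphi_2^\#(\lambda)
  =1-\ip z{\varphi(1/\ol\lambda)}.
\]
Since $\varphi(0)=0$, the function $\lambda^D\Psi(z,\lambda)$ is a monic polynomial
of degree $D$ in $\lambda$, whose coefficients are polynomials in $z$. Let
$\lambda_1(z),\dots,\lambda_D(z)$ be its roots, repeated according to multiplicity.

Let $z\in\ol{\bB_2}$. Since $\varphi(\bD)\subset\bB_2$, all roots lie in $\ol\bD$,
and $e^{i\theta}$ is a root if and only if $z=\gamma(\theta)$. Such a root is simple,
because
\begin{equation}\label{eqn:simple}
  \partial_\lambda\Psi(\gamma(\theta),e^{i\theta})=v(\theta)e^{-i\theta}.
\end{equation}
As $\varphi$ is injective on $\bT$, there is exactly one root on $\bT$ if
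$z\in\Gamma$, and there is none otherwise. By continuity of the roots and the
implicit function theorem, there is a bounded open set $U\supset\Gamma$ in $\bC^2$
with the following property. On $U$, one root is a holomorphic function $\Lambda$
with $\Lambda(\gamma(\theta))=e^{i\theta}$, and the other roots stay in a compact
subset of $\bD$. Near a compact subset of $\ol{\bB_2}\setminus\Gamma$, all roots
stay in a compact subset of $\bD$.

Put $\kappa=c/v$, so that $\frac13<\kappa<\frac23$. Choose a Laurent polynomial
$\beta$ with $|\beta(e^{i\theta})-e^{\kappa(\theta)/2}|<\eta/2$ for all $\theta$, and
define
\[
  g_\delta(z)=\sum_{j=1}^D\lambda_j(z)^N
  \Big(\delta^{-1}\det\big(\varphi(\lambda_j(z)),z\big)
  -\beta(\lambda_j(z))\,\lambda_j(z)^N\Big).
\]
For small $\delta$, this is a polynomial in $z$ and in the roots that is symmetric
in the roots. Hence it is a polynomial in $z$.

Roots that stay in a compact subset of $\bD$ contribute terms that are exponentially
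small in $N$. By Cauchy's estimates, $g_\delta$ and $Rg_\delta$ therefore tend to
zero uniformly on compact subsets of $\ol{\bB_2}\setminus\Gamma$. Similarly, after
shrinking $U$, we have $g_\delta=G+o(1)$ and $Rg_\delta=RG+o(1)$ on $U$, where
\[
  G=\Lambda^N\big(\delta^{-1}\tau-\beta(\Lambda)\Lambda^N\big),\qquad
  \tau(z)=\det\big(\varphi(\Lambda(z)),z\big).
\]

\emph{Step 2: Proof of {\rm(a)}.} For $z\in U\cap\ol{\bB_2}$, write
$\Lambda(z)=(1-y)e^{i\theta}$ with $y\ge0$. In the following estimates, we shrink
$U$ as needed, in a way that only depends on $\varphi$, $c$ and $\beta$. We may
assume that $|\beta(\Lambda)|\le2$. By \eqref{eqn:simple}, we may also assume that
$|\partial_\lambda\Psi(z,\lambda)|\approx c$ for all $\lambda$ in a disc of fixed
radius around $e^{i\theta}$ that contains $\Lambda(z)$. Thus, for small $\delta$,
\begin{equation}\label{eqn:near}
  |1-\ip z{\gamma(\theta')}|\lesssim c\,(y+|\theta-\theta'|)
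  \quad\text{if }|\theta-\theta'|\le\pi/N.
\end{equation}
In particular,
\[
  |\det(\gamma(\theta),z)|^2\le1-|\ip z{\gamma(\theta)}|^2\lesssim cy.
\]
Moreover, $|\tau(z)-\det(\gamma(\theta),z)|\le y\max_{\ol\bD}|\varphi'|\le\sqrt{cy}$
if $U$ is small. Consequently, $\delta^{-1}|\tau|\lesssim\sqrt{Ny}$, and
\begin{equation}\label{eqn:G}
  |\Lambda|^N\big(\delta^{-1}|\tau|+|\beta(\Lambda)\Lambda^N|\big)
  \lesssim e^{-Ny}(\sqrt{Ny}+1)\lesssim e^{-Ny/2}.
\end{equation}
Together with Step 1, this proves (a).

\emph{Step 3: Proof of {\rm(b)}.} Let $x\in\{0,1\}$ and
$z=(1-x\delta^2)\gamma_\delta(\theta)$. Then
\[
  \Psi(z,e^{i\theta})=(x+\tfrac12)\delta^2+O(\delta^4),\qquad
  \det(\gamma(\theta),z)=\delta e^{iN\theta}+O(\delta^3).
\]
Since $z=\gamma(\theta)+O(\delta)$, we have $\Lambda(z)=e^{i\theta}+O(\delta)$. So
\eqref{eqn:simple} gives
\[
  0=\Psi(z,\Lambda(z))=\Psi(z,e^{i\theta})
  +\big(v(\theta)e^{-i\theta}+O(\delta)\big)\big(\Lambda(z)-e^{i\theta}\big),
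\]
whence
\[
  \Lambda(z)=e^{i\theta}\Big(1-\frac{(x+\frac12)\delta^2}{v(\theta)}
  +O(\delta^3)\Big),\qquad \tau(z)=\delta e^{iN\theta}+O(\delta^2).
\]
Put $\xi=e^{-(x+1/2)\kappa(\theta)}$. Since $N\delta^2\to c$, it follows that
$\Lambda(z)^N=\xi e^{iN\theta}+o(1)$, and so
\[
  g_\delta(z)=e^{2iN\theta}\,\xi\,\big(1-\beta(e^{i\theta})\xi\big)+o(1).
\]
If $x=0$, then the main term has modulus at most $\eta/2$. If $x=1$, then its
modulus is at least
\[
  e^{-3\kappa/2}(1-e^{-\kappa})-\frac\eta2
  \ge e^{-1}(1-e^{-1/3})-\frac1{400}>\frac1{10}.
\]
This proves (b).

\emph{Step 4: Estimate of $T_{g_\delta}$.} The implied constants may now depend on
$a$. We return to the notation of Step 2. Applying $R$ to the identity
$\Psi(z,\Lambda(z))=0$ yields $R\Lambda=1/\partial_\lambda\Psi(z,\Lambda)$, so
$|R\Lambda|\lesssim1/c$. By \eqref{eqn:G}, the terms of $RG$ in which a power of
$\Lambda$ is differentiated are $\lesssim(N/c)e^{-Ny/2}$. The other terms are
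$O(\delta^{-1})e^{-Ny}$. Hence, for small $\delta$,
\[
  |RG(z)|^2\lesssim\delta^{-4}e^{-Ny}\lesssim\delta^{-4}(1+Ny)^{-4}
  \qquad(z\in U\cap\ol{\bB_2}).
\]
Let $q_l=(1-\delta^2)\gamma(2\pi l/N)$ for $l\in\mathbb Z/N\mathbb Z$. By
\eqref{eqn:near}, there is an index $l$ with
$|1-\ip z{q_l}|\lesssim\delta^2(1+Ny)$. Therefore,
\[
  |Rg_\delta(w)|^2\lesssim\sum_l\frac{\delta^4}{|1-\ip w{q_l}|^4}+o(1)
  \qquad(w\in\bB_2),
\]
and part (c) of Lemma \ref{lem:mult} implies that
\begin{equation}\label{eqn:potential}
  \int_{\bB_2}|K_a(z,w)|\,|Rg_\delta(w)|^2\,d\nu_a(w)
  \lesssim\sum_l\frac{\delta^{2a}}{|1-\ip z{q_l}|^a}+o(1)\qquad(z\in\bB_2).
\end{equation}

Since $\varphi$ is $c$-regular, there is $b>0$, depending on $\varphi$ and $c$,
such that $|1-\ip{\gamma(\theta)}{\gamma(\theta')}|\ge\min(c|\theta-\theta'|,b)$
whenever $|\theta-\theta'|\le\pi$. Given $z$, choose $m$ so that $|1-\ip z{q_m}|$ is
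minimal. By the triangle inequality for $d_K$,
\[
  4|1-\ip z{q_l}|\ge|1-\ip{q_l}{q_m}|\gtrsim\min\big(\delta^2(1+|l-m|),b\big),
\]
where $|l-m|$ is the distance in $\mathbb Z/N\mathbb Z$. As $a>1$, the sum in
\eqref{eqn:potential} is
\[
  \lesssim\sum_{n=1}^\infty n^{-a}+N\delta^{2a}b^{-a}\lesssim1+o(1).
\]
Thus, part (b) of Lemma \ref{lem:mult} shows that
$\limsup_{\delta\to0}\|T_{g_\delta}\|_a\le C_a$ for a constant $C_a$ that only
depends on $a$.

\emph{Step 5: Proof of {\rm(c)}.} Taking $z=0$ in \eqref{eqn:potential} shows that
$\int|Rg_\delta|^2d\nu_a\to0$. Since the polynomials are dense in $\cD_a$, it follows
from Step 4 that $T_{g_\delta}\to0$ strongly. We also have $T_{g_\delta}^*\to0$
strongly, because $Rg_\delta\to0$ locally uniformly in $\bB_2$ and compactly
supported functions are dense in $L^2(\nu_a)$.

Let $\varepsilon>0$. As $T_F$ is compact, there are orthogonal projections $P,Q$ of
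finite rank with $\|T_F-QT_FP\|<\varepsilon$. Then $\|T_{g_\delta}P\|\to0$ and
$\|QT_{g_\delta}\|\to0$. So $T_{F+g_\delta}$ is within $\varepsilon+o(1)$ of the
block diagonal operator
\[
  QT_FP+(I-Q)T_{g_\delta}(I-P),
\]
whose norm is at most $\max(\|T_F\|_a,\|T_{g_\delta}\|_a)$. This proves (c).
\end{proof}

\subsection{The iteration}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Suppose first that $d=2$. Let $c_k=\frac12(\frac32)^k$ and $\eta_k=2^{-k}/400$ for
$k\ge0$, so that $\sum_k\eta_k=\frac1{200}$. Choose $t_k\in(0,2]$ such that
$3\sqrt{c_kt}\le2^{-k}\omega(t)$ for $0<t\le t_k$.

We will construct $c_k$-regular discs $\varphi^{(k)}$ with boundary curves
$\Gamma_k$, a decreasing sequence of relatively open sets $U_k\supset\Gamma_k$ in
$\ol{\bB_2}$, polynomials $g_k$, and radii $\rho_k<\rho_k'<\rho_{k+1}$ taken from the
sequence $(r_j)$. We write $F_k=g_0+\dots+g_k$ and $F_{-1}=0$. The construction
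starts with $\varphi^{(0)}(\lambda)=(\lambda,0)$, $U_0=\ol{\bB_2}$ and
$\rho'_{-1}=\frac12$.

Suppose that $\varphi^{(k)}$ and $U_k$ have been defined and that $|g_j|<\eta_j$ on
$U_k$ for $j<k$. Let
\[
  m_k=\min\big\{|\varphi^{(k)}(\lambda)-\varphi^{(k)}(\lambda')|:
  \lambda,\lambda'\in\bT,\ |\lambda-\lambda'|\ge2^{-k}\big\}>0.
\]
Apply Lemmas \ref{lem:disc} and \ref{lem:main} to $\varphi^{(k)}$, $c_k$ and
$\eta_k$. We choose $\delta_k$ such that $\rho_k=1-\delta_k^2$ is one of the $r_j$,
and we put $\varphi^{(k+1)}=(\varphi^{(k)})_{\delta_k}$ and $g_k=g_{\delta_k}$. If
$\delta_k$ is small enough, then the conclusions of both lemmas hold,
$\rho_k>\rho'_{k-1}$, and
\begin{enumerate}
\item $\Gamma_{k+1}\cup\rho_k\Gamma_{k+1}\subset U_k$;
\item $|g_k|<\eta_k$ on $(\ol{\bB_2}\setminus U_k)\cup\rho'_{k-1}\ol{\bB_2}$;
\item $\|T_{F_k}\|_a\le\max(\|T_{F_{k-1}}\|_a,C_a)+2^{-k}$ for $a=1+\frac1n$,
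$2\le n\le k+2$;
\item $\delta_k\le2^{-k-4}\min(1,\omega(t_k),m_0,\dots,m_k)$.
\end{enumerate}
By (1) and Lemma \ref{lem:main} (b), every $\zeta\in\Gamma_{k+1}$ satisfies
\begin{equation}\label{eqn:open}
  |g_k(\zeta)|<\eta_k\quad\text{and}\quad|F_k(\rho_k\zeta)|>\tfrac1{10}-\tfrac1{200}.
\end{equation}
Choose a relatively open set $U_{k+1}$ with $\Gamma_{k+1}\subset U_{k+1}\subset U_k$
such that \eqref{eqn:open} holds on $\ol{U_{k+1}}$. Then $|F_k|\le\frac1{200}$ on
$\ol{U_{k+1}}$. By uniform continuity of $F_k$, we can choose $\rho_k'>\rho_k$ among
the $r_j$ such that
\begin{equation}\label{eqn:small}
  |F_k(\rho_k'\zeta)|<\tfrac1{100}\qquad(\zeta\in\ol{U_{k+1}}).
\end{equation}
This completes the construction.

By (4) and Lemma \ref{lem:disc}, the discs $\varphi^{(k)}$ converge uniformly to an
analytic disc $\varphi$, and $|\varphi-\varphi^{(k)}|\le m_k/4$ for all $k$. Hence
$\varphi$ is injective on $\bT$. The modulus of continuity of
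$\varphi^{(k+1)}-\varphi^{(k)}$ at $t$ is at most $\min(3\sqrt{c_kt},4\delta_k)$.
Distinguishing the cases $t\le t_k$ and $t>t_k$, we see that this is at most
$2^{-k}\omega(t)$. Summing over $k$ gives (a).

By (2), the series $f=\sum_kg_k$ converges locally uniformly in $\bB_2$. We have
$|g_k|<\eta_k$ outside of $U_k\setminus U_{k+1}$, and these sets are pairwise
disjoint. Thus, $|f|\le C_0+\frac1{200}$.

Let $\zeta\in\varphi(\bT)$. Then $\zeta\in\ol{U_k}$ for all $k$. It follows from (2)
that $|f-F_k|\le\frac1{200}$ on $\rho_k'\ol{\bB_2}$. So \eqref{eqn:open} and
\eqref{eqn:small} yield
\[
  |f(\rho_k\zeta)|\ge\tfrac9{100}\quad\text{and}\quad
  |f(\rho_k'\zeta)|\le\tfrac2{100}\qquad(k\ge0),
\]
which proves (b).

Finally, let $a=1+\frac1n$ with $n\ge2$. By (3), the sequence $(\|T_{F_k}\|_a)_k$ is
bounded, so $\|T_f\|_a<\infty$ by Fatou's lemma. For general $d\ge2$, we regard
$\varphi$ as a disc in $\ol{\bB_2}\times\{0\}\subset\ol{\bB_d}$ and $f$ as a function
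of the first two variables. Then (a) and (b) remain valid, and Lemma
\ref{lem:mult} (a) shows that $f\in\Mult(\cD_b(\bB_d))$ for all $b>1$. This is (c).
\end{proof}

\subsection{Sharpness}
Let $z:[0,1)\to\bB_d$ be a curve that tends to $\zeta\in\partial\bB_d$, and let
$\pi(r)=\ip{z(r)}\zeta\zeta$. The curve is called \emph{special} if
\[
  |z(r)-\pi(r)|^2=o(1-|\pi(r)|^2)\qquad(r\nearrow1).
\]
A theorem of \v Cirka says that a function in $H^\infty(\bB_d)$ that has a limit
along a special curve has a radial limit at $\zeta$; see
\cite[Theorem 8.4.4]{Rudin08}.

\begin{proof}[Proof of Proposition \ref{prop:holder}]
By Fatou's theorem for $f\circ\varphi$ and \v Cirka's theorem, it is enough to show
that $z(r)=\varphi(r\lambda)$ is special for each $\lambda\in\bT$. Let
$\zeta=\varphi(\lambda)$. The Schwarz lemma gives
$1-|\pi(r)|^2\ge1-|z(r)|^2\ge1-r^2$.

If $(1-|z(r)|)/(1-r)\to\infty$, then the curve is special because
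\[
  |z(r)-\pi(r)|^2\le|z(r)-\zeta|^2=O(1-r).
\]
Otherwise, this quotient has a finite lower limit. In this case, the
Julia--Carath\'eodory theorem \cite[Theorem 8.5.6]{Rudin08} asserts that the
components of $z(r)$ orthogonal to $\zeta$ are $o(\sqrt{1-r})$, so the curve is again
special.
\end{proof}

\section{Proof of Theorem \ref{thm:fatou}}\label{sec:fatou}

In this section, all implied constants only depend on $d$. By Lemma \ref{lem:lip},
the function $f_r$ is nearly constant on $d_K$-balls of radius much smaller than
$\sqrt{1-r}$. We will show that, at scales somewhat larger than $\sqrt{1-r}$, it has
almost the same $\mu$-averages as its weak-$*$ limit. This holds for every
representing measure $\mu$, however singular. The proof is a quantitative version of
the commutator argument behind Henkin's theorem; cf.\
\cite[Sections 6.5 and 9.3]{Rudin08}.

\begin{lem}\label{lem:rate}
Let $\mu$ be a representing measure and let $f\in H^\infty(\bB_d)$ with
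$\|f\|_\infty\le1$. Then $f_r$ converges to some $F$ in the weak-$*$ topology of
$L^\infty(\mu)$, and
\[
  \Big|\int(f_r-F)\,h\,d\mu\Big|\lesssim\Lip(h)\,\sqrt{1-r}\,\log\frac e{1-r}
\]
for all $0\le r<1$ and all Lipschitz functions $h$ on $\partial\bB_d$.
\end{lem}

\begin{proof}
We may assume that $\Lip(h)\le1$. Let $K=K_d$ be the Cauchy kernel. For
$z,\zeta\in\partial\bB_d$ with $z\ne\zeta$, put
\[
  \psi_z(\zeta)=(h(z)-h(\zeta))K(z,\zeta).
\]
Then $|\psi_z(\zeta)|\le|1-\ip z\zeta|^{1/2-d}$, so
$\|\psi_z\|_{L^1(\sigma)}\lesssim1$ by \eqref{eqn:volume}. Hence
\[
  \psi=h+\int\psi_z\,d\mu(z)
\]
belongs to $L^1(\sigma)$. If $g\in A(\bB_d)$ and $0<t<1$, then the Cauchy formula
gives
\[
  h(z)g(tz)=\int g(\zeta)h(\zeta)K(tz,\zeta)\,d\sigma(\zeta)
  +\int g(\zeta)(h(z)-h(\zeta))K(tz,\zeta)\,d\sigma(\zeta).
\]
As a function of $z$, the first integral belongs to $A(\bB_d)$, and its value at the
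origin is $\int gh\,d\sigma$. We integrate with respect to $\mu$ and let
$t\nearrow1$. Since $|K(tz,\zeta)|\le2^d|K(z,\zeta)|$, dominated convergence yields
\begin{equation}\label{eqn:transfer}
  \int gh\,d\mu=\int g\psi\,d\sigma\qquad(g\in A(\bB_d)).
\end{equation}

We claim that
\begin{equation}\label{eqn:rotation}
  \int|\psi(e^{i\theta}\zeta)-\psi(\zeta)|\,d\sigma(\zeta)
  \lesssim|\theta|^{1/2}\log\frac{2\pi}{|\theta|}\qquad(0<|\theta|\le\pi).
\end{equation}
Since $|h(e^{i\theta}\zeta)-h(\zeta)|\le|\theta|^{1/2}$, it suffices to prove this
for $\psi_z$, uniformly in $z$. Write $x(\zeta)=|1-\ip z\zeta|$, and note that
$|x(e^{i\theta}\zeta)-x(\zeta)|\le|\theta|$. By \eqref{eqn:volume}, the integrals of
$|\psi_z(\zeta)|$ and of $|\psi_z(e^{i\theta}\zeta)|$ over $\{x\le2|\theta|\}$ are
$\lesssim|\theta|^{1/2}$. On $\{x>2|\theta|\}$, we have
\[
  |\psi_z(e^{i\theta}\zeta)-\psi_z(\zeta)|
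  \lesssim\frac{|\theta|^{1/2}}{x^d}+x^{1/2}\frac{|\theta|}{x^{d+1}}
  \lesssim\frac{|\theta|^{1/2}}{x^d}.
\]
Another application of \eqref{eqn:volume} proves the claim.

Now let $0\le r<r'<1$, and let $P$ be the Poisson kernel of the unit disc at the
point $r/r'$. Then
$f_r(\zeta)=\int f_{r'}(e^{-i\theta}\zeta)P(\theta)\,\frac{d\theta}{2\pi}$. From
\eqref{eqn:transfer} and the rotation invariance of $\sigma$, we obtain
\[
  \int(f_r-f_{r'})h\,d\mu=\int_{-\pi}^\pi P(\theta)\int f_{r'}(\zeta)
  \big(\psi(e^{i\theta}\zeta)-\psi(\zeta)\big)\,d\sigma(\zeta)\,\frac{d\theta}{2\pi}.
\]
We have $P(\theta)\lesssim\varepsilon/(\varepsilon^2+\theta^2)$ with
$\varepsilon=1-r/r'\le1-r$. So \eqref{eqn:rotation} shows that
\[
  \Big|\int(f_r-f_{r'})h\,d\mu\Big|\lesssim\sqrt\varepsilon\,\log\frac e\varepsilon
  \lesssim\sqrt{1-r}\,\log\frac e{1-r}.
\]
The family $(f_r)$ is bounded and Lipschitz functions are dense in $L^1(\mu)$, so the
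weak-$*$ limit $F$ exists. Letting $r'\nearrow1$ finishes the proof.
\end{proof}

Applying \eqref{eqn:transfer} to $f_r$ and letting $r\nearrow1$, we also see that
\begin{equation}\label{eqn:weak_star}
  \int Fh\,d\mu=\int f\psi\,d\sigma.
\end{equation}
Here, $f$ is identified with its $\sigma$-almost everywhere defined boundary
function, and $\psi$ only depends on $h$ and $\mu$.

The two estimates in Lemmas \ref{lem:lip} and \ref{lem:rate} allow us to compare
$(f_r)$ with a martingale. Such comparisons are a classical tool for Lebesgue measure
on the circle; see for instance \cite{Makarov90}. In our setting, $\mu$ need not be
doubling, and Lemma \ref{lem:rate} does not apply to indicator functions. We
therefore replace dyadic partitions with a filtration that is generated by noisy
observations of a random point.

\begin{proof}[Proof of Theorem \ref{thm:fatou}]
(a) We may assume that $\|f\|_\infty\le1$. The set on which $L_tf$ does not converge
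is a Borel set. Fix a representing measure $\mu$, and let $F$ be a Borel
representative of the limit in Lemma \ref{lem:rate}, with $|F|\le1$. It suffices to
show that $L_tf\to F$ $\mu$-almost everywhere. For $n\ge0$, let
\[
  u_n(\zeta)=\int_n^{n+1}f\big((1-e^{-2x})\zeta\big)\,dx.
\]
If $t=1-e^{-2N}$, then $L_tf=\frac1N\sum_{n<N}u_n$. As $f$ is bounded, we only have
to show that these averages tend to $F$ $\mu$-almost everywhere. Lemmas
\ref{lem:lip} and \ref{lem:rate} give $|u_n|\le1$ and
\begin{equation}\label{eqn:two}
  \Lip(u_n)\lesssim e^n,\qquad
  \Big|\int(u_n-F)h\,d\mu\Big|\lesssim(n+1)e^{-n}\Lip(h).
\end{equation}

For $j\ge1$ and $\zeta,y\in\partial\bB_d$, let
\[
  p_j(\zeta,y)=\alpha_j\max\big(1-e^jd_K(\zeta,y),0\big),
\]
where $\alpha_j$ is chosen so that $\int p_j(\zeta,y)\,d\sigma(y)=1$. By unitary
invariance, $\alpha_j$ does not depend on $\zeta$. By \eqref{eqn:volume}, we have
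$\alpha_j\approx e^{2dj}$ and
\begin{equation}\label{eqn:tv}
  \int|p_j(\zeta,y)-p_j(\zeta',y)|\,d\sigma(y)\lesssim e^jd_K(\zeta,\zeta').
\end{equation}
Let $Z$ be a random point with law $\mu$. Let $Y_1,Y_2,\dots$ be random points that,
conditionally on $Z$, are independent with laws $p_j(Z,\cdot)\,d\sigma$. We write
$\bE_j$ for the conditional expectation given $Y_1,\dots,Y_j$, and we put
$X_n=u_n(Z)$ and $X=F(Z)$. Since $d_K(Y_j,Z)\le e^{-j}$, the point $Z$ is determined
by the sequence $(Y_j)$. By the martingale convergence theorem,
\begin{equation}\label{eqn:martingale}
  \lim_{j\to\infty}\bE_jX=X\quad\text{almost surely}.
\end{equation}

The first estimate in \eqref{eqn:two} shows that $|X_n-u_n(Y_j)|\lesssim e^{n-j}$,
hence
\begin{equation}\label{eqn:fine}
  |X_n-\bE_jX_n|\lesssim e^{n-j}.
\end{equation}
Next, let $H$ be a Borel function of $j$ variables with $|H|\le1$, and define
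\[
  h(\zeta)=\int H(y_1,\dots,y_j)\prod_{l=1}^jp_l(\zeta,y_l)\,
  d\sigma(y_1)\cdots d\sigma(y_j).
\]
Changing one factor at a time and using \eqref{eqn:tv}, we find that
$\Lip(h)\lesssim\sum_{l\le j}e^l\lesssim e^j$. Moreover,
$\bE[(X_n-X)H(Y_1,\dots,Y_j)]=\int(u_n-F)h\,d\mu$. Taking the supremum over $H$, we
deduce from the second estimate in \eqref{eqn:two} that
\begin{equation}\label{eqn:coarse}
  \bE\,|\bE_jX_n-\bE_jX|\lesssim(n+1)e^{j-n}.
\end{equation}

Let $n^\pm=n\pm\lfloor\sqrt n\rfloor$ and $D_n=\bE_{n^+}X_n-\bE_{n^-}X_n$. Then
\[
  X_n=\bE_{n^-}X+\big(\bE_{n^-}X_n-\bE_{n^-}X\big)+\big(X_n-\bE_{n^+}X_n\big)+D_n.
\]
The first term tends to $X$ almost surely by \eqref{eqn:martingale}. By
\eqref{eqn:coarse}, the $L^1$ norms of the second term are summable, so it tends to
zero almost surely. The third term tends to zero by \eqref{eqn:fine}.

It remains to show that $S_N=\sum_{n<N}D_n$ is $o(N)$ almost surely. We have
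$|D_n|\le2$, and $\bE[D_n\ol{D_m}]=0$ whenever $m^-\ge n^+$. Hence
$\bE|S_N|^2\lesssim N^{3/2}$, and so
\[
  \sum_{k=1}^\infty\bE\,\big|k^{-4}S_{k^4}\big|^2\lesssim\sum_{k=1}^\infty k^{-2}<\infty.
\]
Thus, $S_N/N\to0$ almost surely along the fourth powers. Since the $D_n$ are
uniformly bounded and $(k+1)^4/k^4\to1$, the same holds along all integers. We
conclude that $\frac1N\sum_{n<N}u_n(Z)\to F(Z)$ almost surely, which proves (a).

(b) The ``if'' part follows from (a). Conversely, let $E$ be compact, non-empty and
totally null. By \cite[Theorem 10.1.2]{Rudin08}, there is $h_0\in A(\bB_d)$ with
$h_0=1$ on $E$ and $|h_0|<1$ elsewhere. The function $h=1-\frac12(1-h_0)^{1/2}$ has
the same properties, and in addition $|1-h|\lesssim1-|h|$. For any integers
$0<n_0<n_1<\dots$, the series $f=\sum_{k\ge0}(-1)^kh^{n_k}$ converges in $\bB_d$.
Grouping its terms in pairs shows that
\[
  |f|\le\sum_{n=0}^\infty|h^n-h^{n+1}|=\frac{|1-h|}{1-|h|}\lesssim1.
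\]
The partial sum $P_k=\sum_{j\le k}(-1)^jh^{n_j}$ belongs to $A(\bB_d)$. On $E$, it
equals $1$ for even $k$ and $0$ for odd $k$. Once $n_0,\dots,n_k$ are chosen, pick
$t_k\in(1-2^{-k},1)$ such that $|L_{t_k}P_k-P_k|<\frac18$ on $E$. Then pick
$n_{k+1}>n_k$ so large that $\sum_{n\ge n_{k+1}}|h|^n<\frac18$ on $t_k\ol{\bB_d}$.
With these choices, $|L_{t_k}f-P_k|<\frac14$ on $E$ for all $k$. Therefore,
$(L_{t_k}f(\zeta))_k$ diverges for every $\zeta\in E$.
\end{proof}

We finish by relating the two main results. The proof of Theorem \ref{thm:fatou}
shows that, with respect to a representing measure, $(f_r)$ differs from a convergent
martingale by a bounded error whose values at well separated scales are nearly
uncorrelated. Logarithmic averaging removes such an error. Theorem \ref{thm:counter}
shows that the error itself need not tend to zero when $d\ge2$. In the construction,
it is produced by the two terms of $g_\delta$, which cancel on the boundary of the
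perturbed disc but decay at different rates along the radii of the ball.

Theorem \ref{thm:fatou} applies in particular to multipliers of $\cH_s$. For
$0<s<\frac{d-1}2$, we do not know if their logarithmic means always converge outside
of a $\Mult(\cH_s)$-totally null set, which is a more restrictive requirement.

\end{document}
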